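\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\pih}{\widehat{\pi}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\DW}{\mathrm{DW}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\bd}{\partial}

\begin{document}

\title{The closed 3-manifolds that involutory Hopf algebras can distinguish}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when two closed, oriented 3-manifolds have the same Kuperberg
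invariant for every involutory Hopf algebra of invertible dimension. This
happens if and only if some isomorphism between the profinite completions of
their fundamental groups preserves the fundamental class. Consequently the
invariants determine a prime 3-manifold, with its orientation, outside four
families of graph manifolds in which we describe all coincidences. They
determine every irreducible manifold with a hyperbolic piece, but they
classify lens spaces only up to oriented homotopy equivalence. For hyperbolic
pieces the proof relies on a recent rigidity theorem of Xu.
\end{abstract}

\section{Introduction}

This paper measures the exact strength of a family of 3-manifold invariants.
Kuperberg \cite{K} assigned a scalar $\sharp(M,H)$ to each closed, oriented
3-manifold $M$ and each finite-dimensional, involutory Hopf algebra $H$ whose
dimension is non-zero in the ground field. The scalar is the value of a tensor
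expression read from a Heegaard diagram. He proved that when $M$ is
irreducible, the expression itself, taken modulo the axioms, remembers $M$. He
conjectured that inequivalent expressions always take different values in some
Hopf algebra, so that the scalars would remember $M$ too.

Call $M$ and $M'$ \emph{Hopf equivalent} if $\sharp(M,H)=\sharp(M',H)$ for
every such $H$ over every field. We will show that $M$ and $M'$ are Hopf
equivalent if and only if there is an isomorphism between the profinite
completions of their fundamental groups which takes $[M]$ to $[M']$
(Theorem~\ref{main}). We will also list all Hopf equivalent pairs
(Theorem~\ref{list}). For most manifolds, including all hyperbolic ones, the
scalars determine both the manifold and its orientation.

In particular we settle the three test cases proposed in \cite{K}. Some Hopf
algebra separates $L(3,1)$ from $L(3,2)$, and some Hopf algebra separates
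$L(8,1)$ from $L(8,3)$, but none separates $L(7,1)$ from $L(7,2)$. In terms of
the tracial product and coproduct, the equation
$$\Delta^{abcdefg}M_{abcdefg}=\Delta^{abcdefg}M_{acegbdf}$$
holds in every involutory Hopf algebra of invertible dimension, although by
Kuperberg's theorem it cannot be derived from the axioms by substitution.

That the conjecture must fail somewhere can be seen from earlier work. Barrett
and Westbury \cite{BW} identified $\sharp(M,H)$ with a Turaev--Viro invariant,
and Funar \cite{Funar} used the congruence theorem of Ng and Schauenburg
\cite{NS} to find distinct torus bundles with the same Turaev--Viro invariants.
Funar also raised the possibility that, for geometric manifolds with infinite
fundamental group, these invariants carry the same information as the
profinite completion. Liu \cite{Liu:hempel} showed that they can carry more.
Our theorem says that a statement of this kind becomes true, for all closed
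manifolds, if one keeps only the integral fusion categories and adds the
fundamental class to the completion.

In the positive direction, group algebras already determine the profinite
completion, about which much is now known. Wilton and Zalesskii
\cite{WZ:geometries,WZ:decompositions} showed that it detects the geometric
decomposition. Hempel \cite{Hempel} and Wilkes
\cite{Wilkes:seifert,Wilkes:graph} analyzed Seifert and graph manifolds, Liu
\cite{Liu:almost} proved that it determines a hyperbolic manifold up to finite
ambiguity, and Xu \cite{Xu:almost} treated mixed manifolds. Recently Xu
\cite{Xu:rigid} removed the ambiguity in the hyperbolic case; see also Hou
\cite{Hou}. We quote this last result from the preprints, and use it only for
hyperbolic manifolds and hyperbolic pieces. Our analysis of Seifert pieces
follows the ideas of Wilkes and Xu, but has to keep track of the fundamental
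class. The two main new steps are that Hopf algebras detect this class
(Lemma~\ref{dw}), and that they detect nothing further (Theorem~\ref{invariance}
and Proposition~\ref{irreducible}).

Lens spaces show both steps in miniature. The Dijkgraaf--Witten invariants of
$L(p,q)$ for cyclic groups are Gauss sums, which determine $q$ up to squares
modulo $p$. They are not given to us in the form $\sharp(M,H)$, but we will
recover them by interpolation from Hopf algebras built out of wreath products.
On the other hand, $\sharp(L(p,q),H)$ is a pairing of two vectors, one for each
solid torus, in a representation of some $\SL_2(\Z/n)$. Because the dimensions
of $H$-modules are integers, the vector of a solid torus is fixed by every
diagonal matrix $\mathrm{diag}(a,a^{-1})$, although most of these matrices do
not come from homeomorphisms of the solid torus. Applying this symmetry on both
sides turns $L(p,q)$ into $L(p,a^2q)$.

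\section{Hopf algebras and fusion categories}

All 3-manifolds will be compact, connected, and oriented, and $M$ and $M'$ will
be closed. We write $M\cong M'$ if there is an orientation-preserving
homeomorphism. All Hopf algebras will be finite-dimensional, involutory, and of
invertible dimension. Such an algebra is semisimple and cosemisimple, and in
characteristic zero the converse holds \cite{LR}.

A fusion category $\cC$ over $\C$ is \emph{integral} if the Frobenius--Perron
dimensions of its objects are integers. It then has a unique spherical
structure for which these are the categorical dimensions \cite{EGNO}. We write
$Z_\cC(M)$ for the resulting Turaev--Viro invariant. If $G$ is a finite group
and $\omega\in H^3(G;\C^*)$, the \emph{Dijkgraaf--Witten invariant} \cite{DW}
is, up to a factor of $|G|$, the sum
$$\DW(M,G,\omega)=\sum_{\rho:\pi_1(M)\to G}\langle\omega,\rho_*[M]\rangle .$$
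It equals $|G|Z_\cC(M)$ for $\cC=\mathrm{Vec}_G^\omega$. We will use three
facts.

\begin{description}
\item[1.] If $H$ is a complex Hopf algebra, then $\Rep(H)$ is integral and
$\sharp(M,H)=(\dim H)Z_{\Rep(H)}(M)$ \cite{BW}.
\item[2.] $Z_\cC$ is the Reshetikhin--Turaev invariant of the Drinfeld center
of $\cC$, and belongs to a topological field theory without anomaly \cite{TV}.
Morita equivalent categories have equivalent centers \cite{EGNO}, and so have
the same invariant.
\item[3.] Suppose that $G=AB$ for subgroups with $A\cap B=1$, and that $\omega$
restricts trivially to $A$ and to $B$. Then $\mathrm{Vec}_G^\omega$ is Morita
equivalent to $\Rep(H)$ for a complex Hopf algebra $H$ of dimension $|G|$, a
bicrossed product \cite{Ostrik,Natale}. Hence $\sharp(M,H)=\DW(M,G,\omega)$.
\end{description}
A change of orientation convention in these statements only replaces $H$ by
$H^{\mathrm{op}}$.

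\begin{lemma}\label{fields} If $Z_\cC(M)=Z_\cC(M')$ for every integral $\cC$,
then $M$ and $M'$ are Hopf equivalent.
\end{lemma}
\begin{proof}
The invariant $\sharp(M,H)$ is a power of $\dim H$ times an integer polynomial
in the structure constants of $H$, so it commutes with change of scalars. In
characteristic zero, $H$ is defined over a finitely generated field, which
embeds in $\C$, and the first fact applies. In characteristic $p$ we may assume
that the ground field $k$ is algebraically closed. By a theorem of Etingof and
Gelaki \cite{EG}, $H$ is the reduction of a Hopf algebra over the Witt ring
$W(k)$, free of the same rank, which is semisimple and cosemisimple over the
fraction field. The invariants of $M$ and $M'$ for this lift are equal. They
lie in $W(k)$ because $\dim H$ is a unit there, and they reduce to the
invariants for $H$.
\end{proof}

The hypothesis of the third fact is restrictive. The next lemma circumvents it
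by means of the Kaloujnine--Krasner embedding of a group extension in a wreath
product.

\begin{lemma}\label{dw} Hopf equivalent manifolds have the same
Dijkgraaf--Witten invariant for every finite group $Q$ and every
$\omega\in H^3(Q;\C^*)$.
\end{lemma}
\begin{proof}
We may view $\omega$ as a class with finite coefficients. The group $Q$ is a
quotient of a free profinite group, which has cohomological dimension one.
Therefore there is a surjection $p:A\to Q$ from a finite group with
$p^*\omega$ trivial.

Let $W$ be the group of permutations $\sigma$ of the set $A$ for which there is
an element $c(\sigma)\in Q$ with $p(\sigma x)=c(\sigma)p(x)$ for all $x$. The
fibers of $p$ all have the same size, so $c:W\to Q$ is a split surjection. Left
translation embeds $A$ in $W$, and $c$ restricts to $p$. For $m\ge1$, let
$$G_m=\{(\sigma_1,\ldots,\sigma_m)\in W^m : c(\sigma_1)=\cdots=c(\sigma_m)\},$$
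and let $\omega_m$ be the pullback of $\omega$ to $G_m$. Let $G_m$ act on the
set $A$ through its first coordinate, and let $B_m$ be the stabilizer of the
identity. The diagonal copy of $A$ acts simply transitively, so $G_m=AB_m$ and
$A\cap B_m=1$. The class $\omega_m$ is trivial on $A$ by the choice of $p$, and
on $B_m$ because $B_m$ maps trivially to $Q$. Thus there is a Hopf algebra
$H_m$ such that, for every $M$,
$$\sharp(M,H_m)=\DW(M,G_m,\omega_m)
=\sum_{\rho:\pi_1(M)\to Q}w(\rho)^m\,\langle\omega,\rho_*[M]\rangle ,$$
where $w(\rho)$ is the number of lifts of $\rho$ to $W$. Since $c$ splits,
$w(\rho)\ge1$.

Collecting terms, $\sharp(M,H_m)-\sharp(M',H_m)$ is a finite sum
$\sum_{w\ge1}a_ww^m$ with coefficients independent of $m$, and
$\sum a_w=\DW(M,Q,\omega)-\DW(M',Q,\omega)$. If the first sum vanishes for all
$m\ge1$, then every $a_w$ vanishes by the Vandermonde determinant.
\end{proof}

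\section{Profinite completions}

We write $\pih(X)$ for the profinite completion of $\pi_1(X)$. The ring $\Zh$
is torsion-free as a group, and $\Zh\cap\Q=\Z$ in $\Zh\otimes\Q$. So a rational
unit of $\Zh$ is $\pm1$. Since $-1$ is not a square modulo 4, a unit $\lambda$
with $\lambda^2$ rational satisfies $\lambda^2=1$. For a torus $T$ we put
$L(T)=\pih(T)=H_1(T;\Zh)$. If $T$ and $T'$ are oriented, an isomorphism
$L(T)\to L(T')$ is \emph{symplectic} if it has determinant 1.

An isomorphism $f:\pih(M)\to\pih(M')$ is \emph{oriented} if
$(\rho f)_*[M]=\rho_*[M']$ in $H_3(Q;\Z)$ for every continuous homomorphism
$\rho$ from $\pih(M')$ to a finite group $Q$. Completions equipped with a
fundamental class were studied by Sawin and Wood \cite{SW}. The following lemma
is a variation on the standard argument that finite quotients determine the
completion \cite{DFPR}.

\begin{lemma}\label{count} If $M$ and $M'$ have the same Dijkgraaf--Witten
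invariants, there is an oriented isomorphism $\pih(M)\to\pih(M')$.
\end{lemma}
\begin{proof}
For $z\in H_3(Q;\Z)$, let $N_M(Q,z)$ be the number of homomorphisms
$\pi_1(M)\to Q$ that send $[M]$ to $z$, and let $E_M(Q,z)$ be the number of
surjective ones. Since $H^3(Q;\C^*)$ is the character group of $H_3(Q;\Z)$,
Fourier inversion gives $N_M=N_{M'}$. The number $N_M(Q,z)$ is the sum of
$E_M(P,y)$ over all subgroups $P\le Q$ and all $y\in H_3(P;\Z)$ that map to
$z$. So $E_M=E_{M'}$ by induction on $|Q|$.

Write $\pih(M')$ as the inverse limit of a tower of finite quotients $Q_n$. The
surjections $\pih(M)\to Q_n$ that send $[M]$ to the image of $[M']$ form an
inverse system of finite, non-empty sets. A point of the limit is a surjection
$f:\pih(M)\to\pih(M')$ that preserves the fundamental class. By symmetry there
is also a surjection in the other direction. Every surjective endomorphism of
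a finitely generated profinite group is injective, so $f$ is an isomorphism.
\end{proof}

Suppose that $X$ and $X'$ have incompressible torus boundary, so that each
boundary torus gives a subgroup $L(T)\subset\pih(X)$ up to conjugacy. We say
that $f:\pih(X)\to\pih(X')$ \emph{induces} isomorphisms $g_T:L(T)\to L(T')$ if
$T\mapsto T'$ is a bijection of boundary components, and the restriction of $f$
to each $L(T)$ is $g_T$ followed by a conjugation.

We use geometrization and the standard facts about 3-manifold groups in
\cite{AFW}. We also need the following results, in which
$f:\pih(M)\to\pih(M')$ is any isomorphism.

\begin{description}
\item[P1.] The groups of 3-manifolds and 2-orbifolds are good, which means that
completion does not change their cohomology with finite coefficients
\cite{AFW,WZ:decompositions}.
\item[P2.] $M$ and $M'$ have equally many summands $S^1\times S^2$, and their
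irreducible summands can be paired so that $f(\pih(M_i))$ is conjugate to
$\pih(M_i')$ \cite[Theorem A]{WZ:decompositions}.
\item[P3.] If $M$ is aspherical and geometric, then $M'$ has the same geometry
\cite[Theorem 8.4]{WZ:geometries}.
\item[P4.] If $M$ is irreducible and not geometric, there is an $f$-equivariant
isomorphism between the profinite Bass--Serre trees of the two JSJ
decompositions \cite[Theorem 4.3]{WZ:decompositions}. It pairs the tori and the
pieces, hyperbolic with hyperbolic. The restrictions of $f$ to stabilizers give
isomorphisms $g_T:L(T)\to L(T')$ for the tori, and isomorphisms
$f_X:\pih(X)\to\pih(X')$ for the pieces which induce them (see also
\cite{Xu:almost}).
\item[P5.] If $X$ and $X'$ are hyperbolic of finite volume, then every
isomorphism $\pih(X)\to\pih(X')$ is given by a homeomorphism, possibly
reversing orientation, followed by a conjugation (\cite{Xu:rigid}; also
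\cite[Theorem 2.9]{Hou}). Moreover the subgroups $L(T)$ form a malnormal family
in $\pih(X)$ \cite[Lemma 4.5]{WZ:geometries}.
\end{description}

If $M$ and $M'$ are aspherical, then by P1 the map $f$ acts on the groups
$H^3(-;\Z/n)=\Z/n$ as multiplication by a unit $\deg f\in\Zh$. Every class
comes from a finite quotient, so an oriented isomorphism has degree 1. The
degree is unchanged by conjugation and by passing to corresponding finite
covers. If $M$ and $M'$ are oriented circle bundles or torus bundles and $f$
preserves the closure of the fiber group, then the Hochschild--Serre spectral
sequence shows that $\deg f$ is the product of the degrees on the fiber and on
the base.

\begin{lemma}\label{prime} If $f$ is oriented, then so are the isomorphisms
$f_i:\pih(M_i)\to\pih(M_i')$ provided by P2.
\end{lemma}
\begin{proof}
Given $\rho:\pih(M_i')\to Q$, extend it to $\tilde\rho:\pih(M')\to Q$ by
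killing the other free factors. Then $\tilde\rho f$ kills $\pi_1(M_j)$ for
$j\ne i$, and is conjugate to $\rho f_i$ on $\pi_1(M_i)$. The class of a
connected sum in the homology of its fundamental group is the sum of the
classes of its irreducible summands. Hence
$(\rho f_i)_*[M_i]=(\tilde\rho f)_*[M]=\tilde\rho_*[M']=\rho_*[M_i']$.
\end{proof}

\section{\label{matchings}Matchings}

We now define the relation that accounts for all coincidences among the
invariants. Suppose that two 3-manifolds, closed or with torus boundary, are
cut along families of disjoint tori. The tori may be compressible, and we count
the boundary tori among them. A \emph{matching} is an incidence-preserving
correspondence between the two sets of pieces and tori, together with a
symplectic map $g_T:L(T)\to L(T')$ for each torus. Here $T$ and $T'$ are
oriented as boundaries of corresponding sides. We require each pair of
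corresponding pieces to be of one of four types:

\begin{description}
\item[1.] There is an orientation-preserving homeomorphism between the pieces
which induces the maps $g_T$ on the boundary.
\item[2.] Both are thickened tori, and the maps at the two ends agree.
\item[3.] Both are solid tori, and $g_T$ takes the meridian to a unit multiple
of the meridian.
\item[4.] Both are $F\times S^1$, where $F$ is a connected, oriented surface
with non-empty boundary. If $c_i$ are the boundary circles of $F$ and $h$ is the
fiber, then the maps on the boundary are
\begin{equation}\label{e:torus}
g_i(h)=\lambda h',\qquad g_i(c_i)=\lambda^{-1}c_i'+t_ih',
\end{equation}
for a unit $\lambda\in\Zh$ and elements $t_i\in\Zh$ with $\sum t_i=0$.
\end{description}

A matching is \emph{integral} if each $g_T$ takes $H_1(T;\Z)$ to $H_1(T';\Z)$.
An integral matching comes from an orientation-preserving homeomorphism. This
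is clear for the first three types. In the fourth, $\lambda=\pm1$ and the $t_i$
are integers. We realize the sign by reflecting both $F$ and $S^1$, and the
$t_i$ by twisting along vertical annuli.

The basic example comes from Seifert manifolds. A Seifert manifold $X$ with
orientable base is obtained from some $F\times S^1$ by attaching solid tori with
meridians $\alpha_ic_i+\beta_ih$, where $\alpha_i\ge1$. Suppose that $X'$ has the
same $F$ and $\alpha_i$, and that we are given maps on the tori of $\bd X$. A
\emph{scaling} by $\lambda$ consists of elements $t_i\in\Zh$, one for each
solid torus and each boundary torus, such that the given maps have the form
\eqref{e:torus} and
\begin{equation}\label{e:scaling}
\lambda^{-1}\beta_i'=\lambda\beta_i+\alpha_it_i\quad\text{for each solid torus},
\qquad\quad\sum t_i=0 .
\end{equation}
The first equation says that the map \eqref{e:torus} takes the $i$th meridian
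to $\lambda^{-1}$ times the $i$th meridian. So a scaling gives a matching.

Let $K$ be the orientable $I$-bundle over the Klein bottle. It fibers over the
disk with invariants $(2,1)$ and $(2,-1)$. The quotient of $\pi_1(K)$ by
$\pi_1(\bd K)$ has order two, and it acts on $L(\bd K)$ by fixing $h$ and
negating $c_3$. We call these two eigenspaces the \emph{axes} of $K$. A
symplectic map that preserves each axis has the form \eqref{e:torus} with
$t_3=0$. It extends to a scaling, with $t_1=-t_2=(\lambda^{-1}-\lambda)/2$.

The manifold $K$ is also a circle bundle over the M\"obius band, with the two
axes as the fiber and the boundary of a section. So we can describe a Seifert
manifold with non-orientable base by taking $F$ planar and attaching one copy
of $K$ for each cross-cap, as well as the solid tori. We define a scaling by
the same equations, requiring equally many cross-caps and putting $t_i=0$ at
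each of them. By the previous paragraph it again gives a matching.

\section{Matchings and the proof that they preserve the invariant}

Fix an integral fusion category $\cC$ of dimension $D$. We recall the genus one
part of its field theory $Z$ from \cite{Turaev,TV}. An oriented torus $T$ has a
vector space $V(T)$, and a 3-manifold $X$ with torus boundary has a vector
$Z(X)$ in the tensor product of the spaces of its boundary components. Gluing
corresponds to contraction by pairings $V(T)\otimes V(-T)\to\C$. All of this is
natural under orientation-preserving homeomorphisms.

An oriented basis $(m,l)$ of $H_1(T;\Z)$ determines a basis $e_j$ of $V(T)$,
indexed by the simple objects of the center of $\cC$. Their dimensions $d_j$
are positive integers, and $e_0$ is the vector of the solid torus with meridian
$m$. The Dehn twist along $m$ acts by a diagonal matrix $\mathsf t$ whose
entries $\theta_j$ are roots of unity, with $\theta_0=1$. The quarter turn acts
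by a symmetric matrix $\mathsf s$ with $\mathsf s_{0j}=d_j/D$. If we use the
bases with $m=h$ and $l=\pm c_i$ on the boundary of $F\times S^1$, then
\begin{equation}\label{e:verlinde}
Z(F\times S^1)=\sum_j (d_j/D)^{\chi(F)}\,e_j\otimes\cdots\otimes e_j .
\end{equation}
Indeed, pairing this equation with the basis vectors given by solid tori with
meridians $c_i$ yields the Verlinde formula.

The arithmetic input is the following theorem \cite[Theorem II]{DLN}, which
goes back to \cite{CG,SZ,NS}. The action of $\SL_2(\Z)$ on $V(T)$ factors
through $\SL_2(\Z/n)$ for some $n$, and its matrices have entries in
$\Q(\zeta_n)$. If $\sigma_a$ is the automorphism $\zeta_n\mapsto\zeta_n^a$, then
$\mathrm{diag}(a,a^{-1})$ acts by
$$G_a=\sigma_a(\mathsf s)\,\mathsf s^{-1},$$
and this is a signed permutation matrix. (In \cite{DLN} the diagonal matrix
appears as the word
$\mathsf t^a\mathsf s\mathsf t^b\mathsf s\mathsf t^a\mathsf s^{-1}$, where
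$ab\equiv1$.)

\begin{lemma}\label{galois} $G_a$ is a permutation matrix. The permutation
fixes $0$ and preserves the dimensions $d_j$.
\end{lemma}
\begin{proof}
The vector $\mathsf se_0$ has rational entries $d_j/D$, so
$G_a\mathsf se_0=\sigma_a(\mathsf s)e_0=\mathsf se_0$. The entries are
positive, so $G_a$ has no signs and preserves the $d_j$. Transposing
$G_a\mathsf s=\sigma_a(\mathsf s)$ gives
$\mathsf sG_a^{-1}=\sigma_a(\mathsf s)$. Applying this to $e_0$ gives
$G_a^{-1}e_0=e_0$.
\end{proof}

\begin{theorem}\label{invariance} If there is a matching from $M$ to $M'$, then
$Z_\cC(M)=Z_\cC(M')$ for every integral fusion category $\cC$.
\end{theorem}
\begin{proof}
Since $\SL_2(\Z)$ maps onto $\SL_2(\Z/n)$, we can choose for each torus a
homeomorphism $T\to T'$ that agrees with $g_T$ modulo $n$. It induces maps
$V(\pm T)\to V(\pm T')$, which depend only on $g_T$ and which preserve the
pairings. It suffices to show that these maps take $Z(X)$ to $Z(X')$ for each
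piece $X$. We go through the types.

1) and 2) The homeomorphisms of the boundary can be chosen to extend over $X$.

3) In bases that begin with the meridians, $g_T$ is upper triangular. It acts by
some $G_a$ times a power of $\mathsf t$, and both fix $e_0$.

4) Each $g_i$ is the matrix $\mathrm{diag}(\lambda,\lambda^{-1})$ followed by
the power $\lambda t_i$ of a twist along the fiber. By Lemma~\ref{galois}, the
diagonal matrices together permute the terms of \eqref{e:verlinde}. The twists
then multiply the $j$th term by $\theta_j^{\pm\lambda\sum t_i}=1$.
\end{proof}

\section{Profinite completions revisited}

Our next task is to convert an oriented isomorphism to a matching. We treat the
geometries in turn, and record in each case which matching arises.

\begin{lemma}\label{finite} Suppose that $\pi_1(M)$ is finite and that
$f:\pih(M)\to\pih(M')$ is oriented. Then either $M\cong M'$, or $M=L(p,q)$ and
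$M'=L(p,q')$ with $q'\equiv a^2q\pmod p$ for some unit $a$. Any two such lens
spaces have a matching.
\end{lemma}
\begin{proof}
The linking form is determined by the fundamental class in group homology, so
$f$ preserves it. For lens spaces this gives the congruence. Conversely, lift
$a$ to a unit $\lambda\in\Zh$, and write the two meridians of $L(p,q)$ as $m$
and $qm+pl$. The map
$$g(m)=\lambda m',\qquad
g(l)=\lambda^{-1}l'+\frac{\lambda^{-1}q'-\lambda q}{p}\,m'$$
is symplectic and takes $qm+pl$ to $\lambda^{-1}(q'm'+pl')$, so it is a
matching.

Otherwise $M=S^3/\Gamma$ with $\Gamma\subset\mathrm{SO}(4)$ not cyclic, and
$M'\cong\pm M$ \cite[Theorem 2.1.2]{AFW}. We show that no automorphism of
$\Gamma$ negates $[M]$. One of the two projections
$\Gamma\to\mathrm{SO}(3)$ has non-cyclic image, since otherwise $\Gamma$ would
lie in a torus and hence be cyclic. That image has even order. The only free
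involution in $\mathrm{SO}(4)$ is $-1$, which projects trivially, so $\Gamma$
contains a cyclic group $C$ of order 4.

An element of order 4 in $\Gamma$ squares to $-1$, so it is left or right
multiplication by an imaginary unit quaternion. The two kinds cannot both
occur, because $x\mapsto uxv^{-1}$ has a fixed point when $u$ and $v$ are such
quaternions. Therefore all quotients $S^3/C$ are the same oriented manifold
$\pm L(4,1)$. By naturality of the transfer, an automorphism that negates $[M]$
would negate the linking form of this manifold. But $-1$ is not a square
modulo 4.
\end{proof}

A closed Sol manifold is either a torus bundle with Anosov monodromy, or a union
of two copies of $K$. The first Betti number tells the two kinds apart.

\begin{lemma}\label{sol} Suppose that $M$ and $M'$ are Sol manifolds and that
$f:\pih(M)\to\pih(M')$ is oriented. If they are torus bundles, then for suitable
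orientations of the fibers the monodromies are conjugate in $\SL_2(\Zh)$.
Otherwise, after possibly exchanging the halves of $M'$, there is a symplectic
map between the middle tori that preserves all four axes. Either conclusion
gives a matching.
\end{lemma}
\begin{proof}
Consider first torus bundles with fibers $T,T'$ and monodromies $A,A'$. The
subgroup $L(T)$ is the kernel of the map to the torsion-free abelianization
$\Zh$. So $f$ restricts to a map $g:L(T)\to L(T')$ and acts on the quotient by a
unit $u$, with
$$gAg^{-1}=(A')^u,\qquad u\det g=1.$$
We claim that $u=\pm1$. The torsion in the first homology of the $k$-fold cyclic
cover has order $|2-\tr A^k|$. Comparing these orders for $k=1,2$ gives
$\tr A=\tr A'$, and therefore $\tr(A')^u=\tr A'$. Let $\varepsilon$ be an
eigenvalue of $A'$. It is an algebraic unit and not a root of unity, so for every
large $N$ there is a prime ideal modulo which it has order exactly $N$
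\cite{Schinzel}. In the residue field,
$\varepsilon^u+\varepsilon^{-u}=\varepsilon+\varepsilon^{-1}$, whence
$\varepsilon^u=\varepsilon^{\pm1}$ and $u\equiv\pm1\pmod N$. Letting $N$ run
through the factorials proves the claim. Reversing both the base and the fiber
of $M'$ if necessary, we have $u=1$ and $\det g=1$. Cutting along a fiber gives
a matching of type 2.

Now let $M$ be a union of two copies of $K$ along $T$. The quotient
$\pi_1(M)/\pi_1(T)$ is an infinite dihedral group, generated by reflections
$r_1$ and $r_2$ that come from the two halves. Its translation subgroup
corresponds to a double cover which is an Anosov torus bundle. No other double
cover has positive first Betti number, because a homomorphism from a subgroup
of finite index to $\Z$ must kill the intersection of that subgroup with
$\pi_1(T)$. So $f$ respects these covers. By the first case it restricts to a
map $g:L(T)\to L(T')$, and in the quotient it takes $r_2r_1$ to
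$(r_2'r_1')^{\pm1}$.

Every reflection in the completed dihedral group is conjugate to $r_1'$ or
$r_2'$. After conjugating $f$ and renumbering, we may assume that $r_1$ goes to
$r_1'$. After a further conjugation by a lift of $r_1'$ if necessary, $r_2$
goes to $r_2'$. Then $g$ intertwines $r_i$ with $r_i'$, so it preserves the axes.
Computing the degree in the double cover gives $\det g=1$. We saw in
section~\ref{matchings} that such a map extends to a matching of each half.
\end{proof}

The next lemma is an oriented form of results of Wilkes
\cite{Wilkes:seifert,Wilkes:graph}. A flat manifold with $b_1=1$ is a torus
bundle with monodromy of order 2, 3, 4, or 6, and we give it the Seifert
fibration by the orbits of the suspension flow.

\begin{lemma}\label{seifert} Let $X$ and $X'$ be Seifert manifolds which both
have hyperbolic base orbifolds, or are both closed Nil manifolds, or are both
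closed and flat with $b_1=1$. Let $f:\pih(X)\to\pih(X')$ be an isomorphism. If the
manifolds are closed, suppose that $\deg f=1$. If not, suppose that $f$ induces
symplectic maps on the boundary. Then there is a scaling from $X$ to $X'$ with
these boundary maps.
\end{lemma}
\begin{proof}
Let $O$ be the base of $X$ and let $\Phi$ be its orbifold group. The closure of
$\langle h\rangle$ in $\pih(X)$ is a copy of $\Zh$, with quotient
$\widehat\Phi$. We divide the proof into five steps.

1) The fiber. We characterize the closure of $\langle h\rangle$. In the flat
case it is the center. In the other cases it is the set of elements whose
centralizer is open. For a Nil manifold, such an element must project to a
translation, and the translation must vanish because the commutator pairing is
non-degenerate. For a hyperbolic base, suppose that $x\ne1$ in $\widehat\Phi$
has open centralizer. Choose a regular cover of $O$ by an orientable surface $S$
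with $b_1(S)>2$, such that $\pih(S)$ commutes with $x$ and does not contain it.
Then $x$ gives a non-trivial deck transformation that acts trivially on
$H_1(S)$, so its Lefschetz number is negative. This is impossible, because all
of its fixed points are isolated and have index 1.

Thus $f(h)=(h')^\lambda$ for a unit $\lambda$, and $f$ descends to an
isomorphism $\bar f:\widehat\Phi\to\widehat\Phi'$. The base is orientable if and
only if $h$ is central. Given its orientability and its number of boundary
circles, the rank of $H_1(\Phi)$ determines its genus. So $O$ and $O'$ have the
same underlying surface. Until step 5 we assume that it is orientable.

2) The cone points. Let $Q$ be a finite quotient of
$\widehat\Phi\cong\widehat\Phi'$, large enough that the corresponding covers $S$
and $S'$ are surfaces. The $Q$-modules $H_1(S;\Zh)$ and $H_1(S';\Zh)$ are
isomorphic. By the Lefschetz formula, each non-trivial element of $Q$ has equally
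many fixed points on $S$ and on $S'$. All stabilizers are cyclic, so the same is
true of each non-trivial subgroup. These numbers determine the non-free orbits,
by descending induction on the stabilizer. Hence the cone points of $O$ and $O'$
can be paired so that paired cone groups are conjugate in $Q$. By compactness,
they can be paired so that $\bar f$ takes each cone group to a conjugate of its
partner.

We may use equally many solid tori with $\alpha_i=1$ in the descriptions of $X$
and $X'$. Then $\alpha_i=\alpha_i'$, and for each solid torus and each boundary
torus,
$$f(c_i)\ \text{is conjugate to}\ (c_i')^{n_i}(h')^{t_i}$$
for some $n_i,t_i\in\Zh$. On the boundary we take these from the given maps,
so that $n_i=\lambda^{-1}$ there.

3) Non-empty boundary. We have $\sum c_i=0$ in $H_1(X)$. Hence
$\sum(n_ic_i'+t_ih')$ is a $\Zh$-linear combination
$$\mu\sum c_i'+\sum s_i(\alpha_ic_i'+\beta_i'h')$$
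of the defining relations of $H_1(X')$. For each solid torus, subtract
$s_i(\alpha_i,\beta_i')$ from $(n_i,t_i)$. This does not change the element
$(c_i')^{n_i}(h')^{t_i}$, and afterwards every $n_i$ equals $\mu$ and
$\sum t_i=0$. A boundary torus shows that $\mu=\lambda^{-1}$. Applying $f$ to
the relation $c_i^{\alpha_i}h^{\beta_i}=1$ gives
$-\lambda^{-1}\beta_i'+\alpha_it_i+\lambda\beta_i=0$, which is
\eqref{e:scaling}.

4) Empty boundary. A class in $H^2(\Phi;\Z)$ is determined by its rational
degree $e$, which is its value on $S$ divided by $|Q|$, and by its restrictions
$b_i\in\Z/\alpha_i$ to the cone groups. The only constraint is
$e\equiv\sum b_i/\alpha_i$ modulo $\Z$ \cite{FS}. Up to a universal sign, the
central extension $\pi_1(X)$ has $e=\sum\beta_i/\alpha_i$ and $b_i=\beta_i$. By
P1, $H^2(\widehat\Phi;\Zh)=H^2(\Phi;\Z)\otimes\Zh$ has the same description, with
$e\in\Zh\otimes\Q$ and the congruence taken modulo $\Zh$.

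Let $\mu$ be the degree of $\bar f$ on $S$. The map $\bar f^*$ multiplies $e$ by
$\mu$ and $b_i$ by $n_i$. Applying it to the class with $e=1/\alpha_i$, $b_i=1$,
and all other restrictions zero, we find that $n_i\equiv\mu\pmod{\alpha_i}$.
Also, $\bar f^*$ takes the extension class of $X'$ to $\lambda$ times that of
$X$. Therefore
$$\mu\beta_i'\equiv\lambda\beta_i\pmod{\alpha_i},\qquad
\mu\sum\beta_i'/\alpha_i=\lambda\sum\beta_i/\alpha_i .$$
Computing in the circle bundle over $S$ gives $\lambda\mu=\deg f=1$. So
\eqref{e:scaling} holds if we redefine $t_i$ to be
$(\mu\beta_i'-\lambda\beta_i)/\alpha_i$.

5) Non-orientable base. Now the boundary maps satisfy
$g_i(h)=\pm\lambda h'$. Sliding a boundary circle of the base through a
cross-cap negates both $c_i'$ and $h'$ on that torus and changes no other data.
So we may describe $X'$ in such a way that every sign is positive, and the
boundary maps have the form \eqref{e:torus}. We must show that the multisets of
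pairs $(\alpha_i',\beta_i'\bmod\alpha_i')$ and
$(\alpha_i,\lambda^2\beta_i\bmod\alpha_i)$ agree, and that
\begin{equation}\label{e:sum}
\lambda^{-1}\sum\beta_i'/\alpha_i'-\lambda\sum\beta_i/\alpha_i
+\sum_{\bd X}t_i=0 .
\end{equation}
Restrict $f$ to the centralizers of $h$ and $h'$. These belong to double covers
with orientable bases, in which each pair $(\alpha_i,\beta_i)$ occurs twice. Each
boundary torus also has two lifts. On each lift the induced map has the matrix
of $\pm g_i$, and the sign is positive because $h$ goes to $\lambda h'$. Steps
2--4, applied to the double covers, give the equality of the doubled multisets
and twice equation \eqref{e:sum}. This suffices.
\end{proof}

\begin{lemma}\label{jsj} Suppose that $M$ is irreducible and not geometric, and
that $f:\pih(M)\to\pih(M')$ is oriented. Then the maps $g_T$ of P4 are
symplectic. They extend to an orientation-preserving homeomorphism on each
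hyperbolic piece and to a scaling on each Seifert piece.
\end{lemma}
\begin{proof}
The chain complex of the profinite Bass--Serre tree gives a Mayer--Vietoris
sequence, which is natural under equivariant isomorphisms. By P1, its
connecting map $H^2(L(T);\Z/n)\to H^3(\pih(M);\Z/n)$ agrees with the ordinary
connecting map $H^2(T;\Z/n)\to H^3(M;\Z/n)$. The latter is an isomorphism that
identifies the orientation classes. Hence $\det g_T=\deg f=1$.

Let $X$ be a hyperbolic piece. By P5, $f_X$ is conjugate to the map given by a
homeomorphism $\phi$. On each boundary torus, $g_T$ and $\phi_*$ then differ by a
conjugation. Malnormality shows that $\phi(T)=T'$ and that the conjugating
element lies in the abelian group $L(T')$. So $g_T=\phi_*$, and $\phi$ preserves
orientation because $g_T$ is symplectic.

If $X=K$, then $X'=K$, because no other piece has a virtually abelian group. The
map $g_T$ commutes with the involutions that define the axes, so it extends to
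a scaling. Every other Seifert piece has a hyperbolic base, and
Lemma~\ref{seifert} applies.
\end{proof}

\begin{proposition}\label{irreducible} If $M$ and $M'$ are irreducible and there
is an oriented isomorphism $\pih(M)\to\pih(M')$, then there is a matching from
$M$ to $M'$.
\end{proposition}
\begin{proof}
By Lemma~\ref{finite} we may assume that both are aspherical. By P3 and
Lemmas~\ref{sol}--\ref{jsj}, only hyperbolic manifolds and flat manifolds with
$b_1\ne1$ remain. In the hyperbolic case P5 gives a homeomorphism of degree 1.
The remaining flat manifolds are the 3-torus, with $b_1=3$, and the
Hantzsche--Wendt manifold, with $b_1=0$. Each has an orientation-reversing
homeomorphism. So $M\cong M'$ in all of the remaining cases.
\end{proof}

\section{$\sharp(M,H)$ as an almost complete invariant}

We can now assemble the main result.

\begin{theorem}\label{main} For closed, connected, oriented 3-manifolds $M$ and
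$M'$, the following are equivalent:
\begin{description}
\item[1.] $\sharp(M,H)=\sharp(M',H)$ for every finite-dimensional, involutory
Hopf algebra $H$ of invertible dimension, over every field.
\item[2.] $M$ and $M'$ have the same Dijkgraaf--Witten invariants.
\item[3.] There is an oriented isomorphism $\pih(M)\to\pih(M')$.
\item[4.] The prime summands of $M$ and $M'$ can be paired so that each pair has
a matching.
\item[5.] $Z_\cC(M)=Z_\cC(M')$ for every integral fusion category $\cC$.
\end{description}
\end{theorem}
\begin{proof}
Lemma~\ref{dw} shows that 1 implies 2, and Lemma~\ref{count} that 2 implies 3.
Lemma~\ref{prime} and Proposition~\ref{irreducible} show that 3 implies 4.
Theorem~\ref{invariance} shows that 4 implies 5, because $(\dim\cC)Z_\cC$ is
multiplicative under connected sum. Lemma~\ref{fields} closes the circle.
\end{proof}

It remains to decide which matchings relate different manifolds. For a closed
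Seifert manifold, let $e=\sum\beta_i/\alpha_i$, which is the Euler number up to
sign. For a JSJ piece $X$ of a graph manifold, write the fiber of the adjacent
piece on each boundary torus as $\alpha_ic_i+\beta_ih$, and include these terms
in the sum that defines $e(X)$. We use the fibration of $K$ over the disk. The
new $\alpha_i$ are non-zero, because the two fibers on a JSJ torus are not
parallel.

\begin{theorem}\label{list} Let $M$ and $M'$ be prime. They are Hopf equivalent
if and only if $M\cong M'$ or one of the following holds:
\begin{description}
\item[1.] They are lens spaces $L(p,q)$ and $L(p,a^2q)$, with $a$ prime to $p$.
\item[2.] They are Sol manifolds. Either they are torus bundles whose
monodromies, for suitable orientations of the fibers, are conjugate in
$\SL_2(\Zh)$, or they are unions of two copies of $K$ and some symplectic map
between the middle tori preserves all four axes.
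\item[3.] They have geometry $\mathbb H^2\times\R$ and the same base orbifold,
and for some $a$ prime to every $\alpha_i$ their Seifert invariants can be
numbered so that $\beta_i'\equiv a^2\beta_i\pmod{\alpha_i}$.
\item[4.] They are non-geometric graph manifolds with isomorphic, bipartite JSJ
graphs, every piece has $e=0$, and there are symplectic maps on the JSJ tori
which extend to a scaling on each piece.
\end{description}
\end{theorem}
\begin{proof}
Each condition gives a matching. We have seen this except in case 3. There we
lift $a$ to a unit $\lambda$ and solve the first equation of \eqref{e:scaling}
for $t_i$. The sum of the $t_i$ vanishes because $e=e'=0$.

Conversely, suppose that $M$ and $M'$ are Hopf equivalent, so that there is an
oriented isomorphism. By P2, Lemmas~\ref{finite} and \ref{sol}, and the proof of
Proposition~\ref{irreducible}, we need only examine the conclusions of
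Lemmas~\ref{seifert} and \ref{jsj}.

A scaling of closed Seifert manifolds gives
$\beta_i'\equiv\lambda^2\beta_i\pmod{\alpha_i}$ and $e'=\lambda^2e$. If $e\ne0$,
then $\lambda^2$ is rational and so equals 1. If $M$ is flat, then every
$\alpha_i$ divides 12, so $\lambda^2\equiv1\pmod{\alpha_i}$. In both situations
the oriented Seifert invariants agree and $M\cong M'$. What is left is case 3.

Suppose that $M$ is not geometric, and let $\lambda_X$ be the factor of the
scaling on the Seifert piece $X$. If Seifert pieces $X$ and $Y$, possibly equal,
meet along $T$, then $g_T$ preserves the non-zero intersection number of their
fibers. So $\lambda_X\lambda_Y$ is rational, and
\begin{equation}\label{e:adjacent}
\lambda_X\lambda_Y=\pm1 .
\end{equation}

We claim that $M\cong M'$ if every $\lambda_X$ is $\pm1$. A map $g_T$ next to a
hyperbolic piece is integral. A map $g_T$ between Seifert pieces takes two
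independent integer vectors to integer vectors, so it is rational and hence
integral. The $t_i$ of the solid tori are rational by \eqref{e:scaling}, so they
are integers too. Thus the whole matching is integral, which proves the claim.

If $M$ has a hyperbolic piece, then $\lambda_X=\pm1$ for every Seifert piece next
to one, because the map on their common torus is integral. By
\eqref{e:adjacent} and connectedness, the same holds for all Seifert pieces, and
$M\cong M'$.

If $M$ has no hyperbolic piece, then every $\lambda_X$ has the form
$\pm\lambda^{\pm1}$ for a single unit $\lambda$. If $\lambda^2=1$, we can
multiply all $g_T$, $\lambda_X$, and $t_i$ by $\lambda$. Equations
\eqref{e:torus} and \eqref{e:scaling} remain true, and the claim gives
$M\cong M'$. Suppose then that $\lambda^2\ne1$, so that $\lambda^2$ is not
rational. By \eqref{e:adjacent}, the JSJ graph has no odd cycle. In any piece $X$
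we have
$$\beta_i'/\alpha_i'=\lambda_X^2\,\beta_i/\alpha_i+\lambda_Xt_i .$$
For a solid torus this is \eqref{e:scaling}. For a boundary torus it holds
because \eqref{e:torus} takes the adjacent fiber to a unit multiple of the
adjacent fiber. Summing gives $e(X')=\lambda_X^2e(X)$, which forces
$e(X)=e(X')=0$. This is case 4.
\end{proof}

All four cases contain pairs that are not homeomorphic with either orientation.
For the first, take $L(7,1)$ and $L(7,2)$. For the second, take Funar's bundles
\cite{Funar}. For the third, take the Seifert manifolds over the sphere with
invariants
$$(7,1),(7,1),(7,-2)\qquad\text{and}\qquad(7,2),(7,2),(7,-4).$$
For the fourth, drill a regular fiber out of each of these, and glue in the
product of a punctured torus and a circle so that fibers are exchanged with
boundaries of sections. We can then scale the old piece by a unit
$\lambda\equiv3\pmod 7$ and the new piece by $\lambda^{-1}$.

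\begin{corollary} Suppose that every irreducible summand of $M$ is hyperbolic or
has a hyperbolic JSJ piece. Then the scalars $\sharp(M,H)$ determine $M$, up to
orientation-preserving homeomorphism, among all closed, connected, oriented
3-manifolds. In particular, if $M$ is chiral, then
$\sharp(M,H)\ne\sharp(M,H^{\mathrm{op}})$ for some $H$.
\end{corollary}

Case 1 of Theorem~\ref{list} is Whitehead's criterion for oriented homotopy
equivalence of lens spaces. Since 2 is a square modulo 7, while 2 is not a
square modulo 3 and 3 is not a square modulo 8, we obtain the answers stated in
the introduction.

\section{Unresolved questions}

Theorem~\ref{main} concerns closed manifolds. Kuperberg's Heegaard category also
contains expressions that come from manifolds with boundary, and expressions
with free indices. We have not determined when two of those agree in every Hopf
algebra. The proof of Lemma~\ref{dw} uses only bicrossed products, which
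suggests the following replacement for his conjecture.

\begin{conjecture} If two elements of the Heegaard category take the same value
in every complex bicrossed product associated with an exact factorization of a
finite group, then they take the same value in every representation.
\end{conjecture}

We have proved this for the elements that come from closed manifolds, but only
by way of geometrization and profinite rigidity. Is there an algebraic reason
that Dijkgraaf--Witten invariants determine the invariants of all integral
fusion categories? The compactness argument in Lemma~\ref{count} also gives no
estimate. How large must a Hopf algebra be in order to separate two given
manifolds?

Lemma~\ref{galois} fails for general spherical fusion categories. Any two
manifolds that agree in all of those categories must still be related as in
Theorems~\ref{main} and \ref{list}, and by Funar's work the torus bundles of case 2 do agree.
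Do any of the other pairs? Finally, can the framed invariants of non-involutory
Hopf algebras \cite{K2} separate those torus bundles?

\end{document}
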